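\documentclass[12pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\XNLP}{\mathrm{XNLP}}
\newcommand{\XALP}{\mathrm{XALP}}
\newcommand{\LOGCFL}{\mathrm{LOGCFL}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\VP}{\mathrm{VP}}
\newcommand{\VBP}{\mathrm{VBP}}
\newcommand{\VNP}{\mathrm{VNP}}
\newcommand{\GapL}{\mathrm{GapL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Z}{{\bf Z}}

\begin{document}
\title{Simulating Trees by Paths with\\ Square-Root Logarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A dynamic program over a tree with $n$ nodes can be run along a path if its states may grow by a factor $O(\log n)$. This factor bounds the gap between $\XALP$ and $\XNLP$ and the gap between $\LOGCFL$ and $\NL$, and it is the exponent in the classical simulation of arithmetic circuits by branching programs. We reduce it to $O(\sqrt{\log n})$ for computations that may subtract.

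Over every field, a polynomial of degree $d$ with a circuit of size $s$ has an algebraic branching program, and hence a determinantal representation, of size $(sd)^{O(\sqrt{\log d})}$. The previous exponent $O(\log d)$ goes back to Hyafil (1979) and is optimal for monotone computation. The number of solutions of a {\sc Binary CSP} instance of treewidth $k$ is the difference of the numbers of solutions of two polynomial-size instances of pathwidth $O(k\sqrt{\log n})$. Every context-free language is recognized with unbounded error in probabilistic polynomial time and $O(\log^{3/2} n)$ space.
\end{abstract}

\section{Introduction}
\label{section:introduction}

Many algorithms are dynamic programs that sweep over a path or over a tree, and each of these shapes has its own complexity classes. Elberfeld, Stockhusen and Tantau~\cite{EST15} studied the parameterized problems that a nondeterministic machine solves in $f(k)n^{O(1)}$ time and $f(k)\log n$ space. Bodlaender, Groenland, Nederlof and Swennenhuis~\cite{BGNS21} named this class $\XNLP$. They proved that it captures {\sc Bandwidth}, as well as {\sc List Coloring} and {\sc Binary CSP} parameterized by pathwidth. With treewidth in place of pathwidth, the last two problems are complete for the class $\XALP$~\cite{BGJPP22}. It is conjectured in~\cite{BGNS21} that $\XNLP$ is a proper subset of $\XALP$.

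Behind this conjecture lies a quantitative question: \emph{how much does it cost to replace a tree by a path?} The standard simulation balances the tree and traverses it depth first. While it works in one subtree, it remembers one state for each of the $O(\log n)$ levels above. So treewidth $k$ becomes pathwidth $O(k\log n)$, and problems in $\XALP$ are solved in $f(k)\log^2 n$ space.

This factor is much older than the two classes. It appears in the $O(\log^2 n)$ space bound for context-free languages of Lewis, Stearns and Hartmanis~\cite{LSH65}, and in the corresponding bound for $\LOGCFL$, the tree-shaped counterpart of $\NL$ (see~\cite{ACLPT14,PW18} for the connection with width parameters). It also appears in algebraic complexity. There, trees and paths correspond to arithmetic circuits and algebraic branching programs, that is, to the classes $\VP$ and $\VBP$. By the work of Hyafil~\cite{Hyafil79} and of Valiant, Skyum, Berkowitz and Rackoff~\cite{VSBR83}, a circuit of size $s$ and degree $d$ can be simulated by a branching program of size $(sd)^{O(\log d)}$. This is why the determinant is complete for $\VP$ under quasi-polynomial projections~\cite{Valiant79,MP08}. To our knowledge, the order of growth of this exponent has not been improved since.

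There was reason to expect that it cannot be. Complete binary trees have treewidth one and pathwidth $\Theta(\log n)$. Hrube\v{s} and Yehudayoff~\cite{HY16} proved that the exponent is optimal for monotone computation. Komarath, Pandey and Rahul~\cite{KPR22} showed that the monotone branching program size of a homomorphism polynomial is governed exactly by the pathwidth of the pattern.

\paragraph{Our contribution}
We show that with subtraction the overhead drops from $O(\log n)$ to $O(\sqrt{\log n})$. Our main result is that, over every field, circuits of size $s$ and degree $d$ have branching programs and determinantal representations of size
\[ (sd)^{O(\sqrt{\log d})}. \]
In particular, every family in $\VP$ has determinantal complexity $n^{O(\sqrt{\log n})}$.

The simulation is uniform. It can be carried out in polynomial time by a \emph{signed machine}: a nondeterministic machine whose computation paths are counted with signs. This gives the other results in Table~\ref{table:results}. For example, a {\sc Binary CSP} instance of treewidth $k$ can be turned, in logarithmic space, into two instances of pathwidth $O(k\sqrt{\log n})$ whose numbers of solutions differ by the number of solutions of the given instance. All results are unconditional.

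\begin{table}[htb]
\centering
\small
\begin{tabular}{|p{5.1cm}|c|c|c|}
\hline
Quantity & Standard & This paper & Result\\ \hline
Branching program or determinant size for a circuit & $(sd)^{O(\log d)}$ & $(sd)^{O(\sqrt{\log d})}$ & Thm.~\ref{theorem:circuits}\\ \hline
Pathwidth sufficient for counting at treewidth $k$ & $O(k\log n)$ & $O(k\sqrt{\log n})$ & Thm.~\ref{theorem:pathwidth}\\ \hline
Space of a signed machine for $\XALP$ & $f(k)\log^2 n$ & $f(k)\log^{3/2} n$ & Thm.~\ref{theorem:xalp}\\ \hline
Space of a signed or probabilistic machine for $\LOGCFL$ & $O(\log^2 n)$ & $O(\log^{3/2} n)$ & Thm.~\ref{theorem:logcfl}\\ \hline
\end{tabular}
\caption{The standard simulation of trees by paths, and the one given here.}
\label{table:results}
\end{table}

Cancellation is essential to the method. We do not obtain an ordinary nondeterministic simulation, and we do not decide whether $\XNLP=\XALP$ or whether $\VP=\VBP$.

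The idea is as follows. A node and its child must agree on a label of $\ell$ bits. The standard simulation stores the label and compares it later. We use matrices $X_x$ and $Y_z$, indexed by labels, such that $X_xY_z-Y_zX_x$ acts as the identity if $x=z$ and as zero otherwise. The child applies $X_x$ to a register, the parent applies $Y_z$, and we subtract the two orders in which this can happen. The register may already hold data, and the net effect leaves these data unchanged. So three registers can be reused throughout the tree.

Reuse has a price. The contents of a register have an \emph{energy}, and every level of nesting may add $\ell$ to it. At depth $h$ the energy is at most $h\ell$. However, the contents are essentially $O(\ell)$ integer partitions, with the energy as their total size. As an integer $h$ has only $2^{O(\sqrt h)}$ partitions, a register fits in $O(\ell\sqrt h)$ bits.

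\paragraph{Related work}
Evaluating a tree by commutators on three registers follows Ben-Or and Cleve~\cite{BC92}, who built on Barrington's theorem~\cite{Barrington89}. Computing in memory that already holds other data is the idea of catalytic computation~\cite{BCKLS14}. Closest in spirit is the tree evaluation algorithm of Cook and Mertz~\cite{CM24}, which also removes the stack from a depth-first traversal. In their setting a node has a single value of $\ell$ bits. In ours it has a table with $2^\ell$ entries, which does not fit in a register.

The matrices we use are the standard creation and annihilation operators for fermions. Our commutator identity is a finite form of the locality of free fermion fields and of the Borcherds identity in the theory of vertex algebras (see~\cite{Kac98}). We claim no novelty for this algebra, and we prove what we need from scratch. The new point is that it provides $2^\ell$ commutation relations, reusable to depth $h$, on only $2^{O(\ell\sqrt h)}$ states. Products of anticommuting matrices were used earlier by Hrube\v{s}~\cite{Hrubes24} to construct short sum-of-squares formulas.

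Finally, we were prompted by the recently reported refutations of the Exponential Time Hypothesis (see~\cite{OpenAI26} and the account in~\cite{Molter26}). The algorithm in~\cite{OpenAI26} contracts bounded-degree tensor networks faster than their treewidth suggests. Its bound is subexponential in the total size of the network, which for a tree is far above the bounds considered here. We use no result from that work.

\paragraph{Paper overview.}
Section~\ref{section:preliminaries} fixes definitions and states the known results that we use. Section~\ref{section:buildingblocks} constructs the matrices and gives the simulation for general tree networks. Section~\ref{section:applications} derives the results of Table~\ref{table:results}, and Section~\ref{section:conclusion} discusses what remains open.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Basic notions}
We write $[a,b]$ for the set of integers from $a$ to $b$, $\log$ for the logarithm to base $2$, and $\ln$ for the natural logarithm. The symbol $\delta_{xz}$ is $1$ if $x=z$ and $0$ otherwise. The entry of a matrix $M$ in row $c$ and column $c'$ is $M[c,c']$. We think of it as the weight of a step from $c$ to $c'$, so products are read from left to right. The identity matrix is $\Id$, and $\otimes$ is the Kronecker product.

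\subsection{Circuits and branching programs}
An \emph{arithmetic circuit} over a field has input gates labeled by variables or constants, sum gates that compute linear combinations of any number of gates, and product gates that multiply two gates. Its \emph{size} is the number of gates and wires. The \emph{depth} of a gate is the length of a longest path to it from an input gate. We use depth reduction in the following form.

\begin{theorem}[Valiant, Skyum, Berkowitz and Rackoff~\cite{VSBR83}]
\label{theorem:vsbr}
If a polynomial of degree $d\geq 2$ has a circuit of size $s$, then it has a circuit of size $(sd)^{O(1)}$ and depth $O(\log d)$.
\end{theorem}

An \emph{algebraic branching program} is a directed acyclic graph with a source and a sink, whose edges are labeled by polynomials of degree at most one. It computes the sum, over all paths from source to sink, of the product of the labels on the path. Its \emph{size} is its number of vertices. A family of polynomials with polynomially bounded degree and number of variables is in $\VP$ if it has circuits of polynomial size, and in $\VBP$ if it has branching programs of polynomial size. The \emph{determinantal complexity} of a polynomial is the least order of a matrix, with entries of degree at most one, that has this polynomial as its determinant.

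\subsection{Signed machines}
A \emph{signed machine} is a nondeterministic Turing machine with a read-only input tape in which every computation path halts with output $-1$, $0$ or $1$. Its \emph{gap} on an input is the sum of the outputs over all computation paths~\cite{FFK94}. To \emph{abort} is to halt with output $0$. Time and space bounds apply to each path. The gaps of signed machines with polynomial time and logarithmic space form the class $\GapL$. A signed machine \emph{decides} a problem if its gap is positive on yes-instances and zero on no-instances.

\subsection{Treewidth, pathwidth and the class $\XALP$}
A \emph{tree decomposition} of a graph assigns a set of vertices, called a bag, to each node of a tree. Every edge must lie within some bag, and the nodes whose bags contain a given vertex must form a nonempty subtree. The \emph{width} is the largest bag size minus one. If the tree is a path, we have a \emph{path decomposition}. As in~\cite{BGNS21,BGJPP22}, decompositions are supplied with the input.

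\begin{lemma}
\label{lemma:balance}
Given a tree decomposition of width $k\geq 1$ and size $n$, we can compute in $O(\log n)$ space a rooted tree decomposition of the same graph with width $O(k)$ and depth $O(\log n)$, in which the root has an empty bag and every internal node has exactly two children.
\end{lemma}

\begin{proof}
Elberfeld, Jakoby and Tantau~\cite{EJT10} show that, for graphs of treewidth at most a fixed constant, a binary tree decomposition of constant width and logarithmic depth can be computed in logarithmic space. Apply this to the tree of the given decomposition. In each resulting bag, replace every node of that tree by its original bag. The nodes that originally held a given vertex form a subtree, so the new bags that meet this subtree form a subtree as well. Hence we have a tree decomposition of width $O(k)$. Add a new root with an empty bag, and give each node with one child a second child with an empty bag.
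\end{proof}

An instance $I$ of {\sc Binary CSP} has a graph whose vertices are variables, an explicitly listed domain for each variable, and a list of allowed pairs of values for each edge. A \emph{solution} gives each variable a value from its domain so that every edge receives an allowed pair. We write $\#I$ for the number of solutions.

The class $\XALP$ is defined like $\XNLP$, except that the machine also has a stack that does not count towards the space bound. A \emph{pl-reduction} runs in $O(g(k)+\log n)$ space and produces a parameter at most $g(k)$, for a computable function $g$.

\begin{theorem}[Bodlaender et al.~\cite{BGJPP22}]
\label{theorem:xalphard}
Deciding whether an instance of {\sc Binary CSP} has a solution, parameterized by the width of a given tree decomposition, is $\XALP$-hard under pl-reductions.
\end{theorem}

\section{Building Blocks}
\label{section:buildingblocks}

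Throughout this section, $\ell\geq 2$ is an even integer and $h\geq 1$ is an integer. They will be the length of a label and the depth of a tree. We set $J=h\ell+2$, which is even.

\subsection{Configurations and their energy}
\label{subsection:configurations}

A \emph{mode} is a pair $(s,\beta)$, where $s$ is an odd integer with $|s|<J$ and $\beta\in\{0,1\}$. A \emph{state} is a set of modes. A mode $(s,\beta)$ is a \emph{defect} of a state $c$ if either $s>0$ and $(s,\beta)\in c$, or $s<0$ and $(s,\beta)\notin c$. The \emph{energy} $e(c)$ is the sum of $|s|$ over all defects of $c$. Energies are non-negative, and exactly one state has energy zero. For both signs of $s$, we have
\begin{equation}
\label{eq:energy}
e(c\cup\{(s,\beta)\})=e(c)+s \qquad\text{if } (s,\beta)\notin c.
\end{equation}

A \emph{configuration} is an $\ell$-tuple of states, and its energy is the sum of their energies. For $t\in[0,h]$, let $\Omega_t$ be the set of configurations with energy at most $t\ell$. So $\Omega_0\subseteq\Omega_1\subseteq\cdots\subseteq\Omega_h$ and $|\Omega_0|=1$. The next lemma is a version of the classical bound on the number of partitions.

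\begin{lemma}
\label{lemma:encoding}
The configurations in $\Omega_h$ have distinct encodings of length at most $14\ell\sqrt h$ over an alphabet with four symbols. In particular, $|\Omega_h|\leq 2^{O(\ell\sqrt h)}$.
\end{lemma}

\begin{proof}
For each of the $\ell$ states, each $\beta$ and each sign of $s$, list the values $|s|$ of the corresponding defects. These $4\ell$ lists determine the configuration, and the sum of all their entries is its energy.

Consider one list $d_1>\cdots>d_m>0$, with sum $D$. Put $d_{m+1}=0$ and $g_j=d_j-d_{j+1}$. Then $g_j\geq 1$ and $\sum_j jg_j=D$. We write each $g_j$ in binary followed by a comma, and end the list with a semicolon. This takes at most
\[ 1+\sum_{j=1}^m (2+\log g_j)\leq 1+2\sum_{j=1}^m(1+\ln g_j) \]
symbols. Let $\tau=\sqrt h$. The inequality $1+\ln u\leq u$, applied to $u=jg_j/\tau$, gives $1+\ln g_j\leq \ln(\tau/j)+jg_j/\tau$. Therefore
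\[ \sum_{j=1}^m(1+\ln g_j)\leq \ln\frac{\tau^m}{m!}+\frac{D}{\tau}\leq \tau+\frac D\tau . \]
Summing over the lists, the total length is at most $4\ell+8\ell\tau+2h\ell/\tau\leq 14\ell\sqrt h$.
\end{proof}

\subsection{A commutator that compares labels}
\label{subsection:commutator}

Order the modes lexicographically. For a mode $\mu$ and a state $c$, let $\sigma(\mu,c)$ be $(-1)^m$, where $m$ is the number of modes in $c$ that are smaller than $\mu$. Define a matrix $a_\mu$, indexed by states, by
\[ a_\mu[c,c\cup\{\mu\}]=\sigma(\mu,c)\qquad\text{for } \mu\notin c, \]
with all other entries zero. Let $b_\mu$ be its transpose. So $a_\mu$ adds the mode $\mu$, and $b_\mu$ removes it.

\begin{lemma}
\label{lemma:car}
For all modes $\mu$ and $\mu'$, we have $a_\mu b_{\mu'}+b_{\mu'}a_\mu=\delta_{\mu\mu'}\Id$.
\end{lemma}

\begin{proof}
The matrices $a_\mu b_\mu$ and $b_\mu a_\mu$ are diagonal. Their diagonals are the indicators of $\mu\notin c$ and of $\mu\in c$, respectively.

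Now let $\mu\neq\mu'$. Both products are nonzero only in a row $c$ with $\mu\notin c$ and $\mu'\in c$, and there only in the column $(c\cup\{\mu\})\setminus\{\mu'\}$. The two entries are
\[ \sigma(\mu,c)\,\sigma(\mu',c\cup\{\mu\}) \qquad\text{and}\qquad \sigma(\mu',c)\,\sigma(\mu,c\setminus\{\mu'\}). \]
The first differs in sign from $\sigma(\mu,c)\sigma(\mu',c)$ exactly when $\mu<\mu'$, and the second exactly when $\mu'<\mu$. So they cancel.
\end{proof}

Let $y$ be a formal variable. For $\beta\in\{0,1\}$, we define
\[ A_\beta(y)=(y-y^{-1})\sum_s y^s a_{(s,\beta)},\qquad B_\beta=\sum_s b_{(s,\beta)}, \]
where $s$ runs over the odd integers with $|s|<J$. For a \emph{label} $x\in\{0,1\}^\ell$, we define matrices indexed by configurations:
\[ A_x(y)=A_{x_1}(y)\otimes\cdots\otimes A_{x_\ell}(y),\qquad Y_x=B_{x_1}\otimes\cdots\otimes B_{x_\ell}. \]
For a Laurent polynomial $M(y)$, with numbers or matrices as coefficients, let $M^{\leq}$ be the sum of the coefficients of $y^j$ with $j\leq 0$, and let $M^{>}$ be the sum of those with $j>0$. Thus $M^\leq+M^>=M(1)$. We set
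\[ X_x=A_x^{\leq}. \]
Since $A_x(1)=0$, we also have $A_x^>=-X_x$.

The matrices $X_x$ and $Y_x$ have integer entries. If a matrix $M$ is indexed by a set that contains $\Omega_t$, we write $M|_t$ for its submatrix with rows and columns in $\Omega_t$. The following lemma is the heart of the paper.

\begin{lemma}
\label{lemma:commutator}
For all $t\in[0,h-1]$ and all labels $x,z\in\{0,1\}^\ell$,
\[ \Bigl(X_x|_{t+1}\,Y_z|_{t+1}-Y_z|_{t+1}\,X_x|_{t+1}\Bigr)\Big|_t=\delta_{xz}\Id . \]
\end{lemma}

\begin{proof}
For $P\subseteq[1,\ell]$, let $A_x^P(y)$ and $Y_z^P$ be obtained from $A_x(y)$ and $Y_z$ by replacing the factors in the positions of $P$ by $\Id$. By~\eqref{eq:energy}, every nonzero entry of $A_x^P(y)$ has the form
\begin{equation}
\label{eq:entry}
A_x^P(y)[c,c']=\pm\, y^{e(c')-e(c)}\,(y-y^{-1})^{\ell-|P|}.
\end{equation}
So if $y^j$ occurs in this entry, then
\begin{equation}
\label{eq:slack}
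|e(c')-e(c)-j|\leq \ell .
\end{equation}

\medskip\noindent\emph{Step 1: one polynomial, written in two orders.}
The sum $(y-y^{-1})\sum_s y^s$ telescopes to $y^J-y^{-J}$. Hence Lemma~\ref{lemma:car} gives
\[ A_\beta(y)B_{\beta'}+B_{\beta'}A_\beta(y)=\delta_{\beta\beta'}(y^J-y^{-J})\Id . \]
We can therefore define
\[ \Psi_{\beta\beta'}(y)=\delta_{\beta\beta'}y^{J}\Id-A_\beta(y)B_{\beta'}=\delta_{\beta\beta'}y^{-J}\Id+B_{\beta'}A_\beta(y). \]
Let $\Psi(y)=\Psi_{x_1z_1}(y)\otimes\cdots\otimes\Psi_{x_\ell z_\ell}(y)$. As $A_\beta(1)=0$, we have $\Psi(1)=\delta_{xz}\Id$. Expanding the Kronecker product in the two ways gives
\begin{align}
\Psi(y)&=\sum_P (-1)^{\ell-|P|}\,y^{J|P|}\,A_x^P(y)\,Y_z^P, \label{eq:first}\\
\Psi(y)&=\sum_P y^{-J|P|}\,Y_z^P\,A_x^P(y), \label{eq:second}
\end{align}
where $P$ runs over all sets of positions on which $x$ and $z$ agree.

\medskip\noindent\emph{Step 2: only $P=\emptyset$ matters at low energy.}
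Fix $c,c'\in\Omega_t$. Both have energy at most $h\ell-\ell$.

We compute $\Psi^\leq[c,c']$ from~\eqref{eq:first}. Suppose that a set $P\neq\emptyset$ contributes. Then for some configuration $c''$, the entry $A_x^P(y)[c,c'']$ contains a power $y^j$ with $j\leq -J$. By~\eqref{eq:slack},
\[ e(c'')\leq e(c)+j+\ell\leq h\ell-J<0, \]
which is impossible. As $\ell$ is even and $Y_z$ does not depend on $y$, we get $\Psi^\leq[c,c']=(X_xY_z)[c,c']$.

We compute $\Psi^>[c,c']$ from~\eqref{eq:second}. Suppose that a set $P\neq\emptyset$ contributes. Then for some $c''$, the entry $A_x^P(y)[c'',c']$ contains a power $y^j$ with $j>J$. By~\eqref{eq:slack},
\[ e(c')\geq e(c'')+j-\ell>J-\ell>h\ell-\ell, \]
which is again impossible. So $\Psi^>[c,c']=(Y_zA_x^>)[c,c']=-(Y_zX_x)[c,c']$.

Adding the two equalities, we find
\begin{equation}
\label{eq:commutator}
(X_xY_z-Y_zX_x)[c,c']=\Psi(1)[c,c']=\delta_{xz}\,\delta_{cc'}.
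\end{equation}

\medskip\noindent\emph{Step 3: the intermediate configurations lie in $\Omega_{t+1}$.}
By~\eqref{eq:entry}, an entry of $X_x$ between two configurations whose energies differ by $D$ is zero or equals $\pm\bigl(y^D(y-y^{-1})^\ell\bigr)^{\leq}$. If $D>\ell$, then no exponent is non-positive, and this number is zero. If $D<-\ell$, then it is the sum of all coefficients, which is also zero. So $X_x$ changes the energy by at most $\ell$.

In a nonzero term $X_x[c,c'']\,Y_z[c'',c']$ of~\eqref{eq:commutator} we thus have $e(c'')\leq e(c)+\ell$. In a nonzero term $Y_z[c,c'']\,X_x[c'',c']$ we have $e(c'')\leq e(c')+\ell$. In both cases $c''\in\Omega_{t+1}$. Hence~\eqref{eq:commutator} remains true when both matrices are restricted to $\Omega_{t+1}$.
\end{proof}

A commutator of finite matrices has trace zero, so~\eqref{eq:commutator} cannot hold for all configurations. This is why the sets $\Omega_t$ have to grow with $t$.

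For the uniform results we also need to compute with these objects.

\begin{lemma}
\label{lemma:entries}
The entries of $X_x$ have absolute value at most $2^\ell$, and those of $Y_x$ at most $1$. In $(\ell h)^{O(1)}$ time and $O(\ell\sqrt h)$ space, we can test whether a string of length $O(\ell\sqrt h)$ encodes an element of $\Omega_t$, and we can compute $X_x[c,c']$ and $Y_x[c,c']$ from $x$ and the encodings of $c,c'\in\Omega_h$.
\end{lemma}

\begin{proof}
The defects are recovered by adding up the numbers $g_j$ in the encoding. So we can check the format, compute the energy, and test whether a given mode belongs to a given state.

The entry $X_x[c,c']$ is zero unless, for each $i$, the $i$th state of $c'$ arises from that of $c$ by adding one mode of the form $(s,x_i)$. We test this, and compute the product of the signs $\sigma$, by scanning all modes. With $D=e(c')-e(c)$, the entry is this sign times
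\[ \sum_{j\in[0,\ell]:\ D+\ell-2j\leq 0}(-1)^j\binom{\ell}{j}. \]
This sum has absolute value at most $2^\ell$, and its terms can be computed one after another in $O(\ell)$ space. The entry $Y_x[c,c']$ is found in the same way, with modes removed instead of added and without the sum.
\end{proof}

\subsection{Tree networks}
\label{subsection:networks}

We now describe a general dynamic program over a tree. Its values lie in a commutative ring $R$.

\medskip\begin{verse}
{\sc Tree Network}\\
{\bf Input}: A rooted tree of depth at most $h$, in which the root is internal and each internal node $\nu$ has two children $\nu_1,\nu_2$; for each leaf $\nu$, a function $f_\nu:\{0,1\}^\ell\to R$; for each internal node $\nu$, a function $T_\nu:(\{0,1\}^\ell)^3\to R$.\\
{\bf Output}: The \emph{value} $f_{\mathrm{root}}(0^\ell)$, where for each internal node $\nu$,
\[ f_\nu(w)=\sum_{x,z\in\{0,1\}^\ell}T_\nu(w,x,z)\,f_{\nu_1}(x)\,f_{\nu_2}(z). \]
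\end{verse}\medskip

We use three \emph{registers}, each holding a configuration. Let $S_t=\Omega_t\times\Omega_t\times\Omega_t$. For a matrix $M$ indexed by $\Omega_t$ and $r\in\{1,2,3\}$, let $M^{(r)}$ be the matrix indexed by $S_t$ that acts as $M$ on register $r$ and as $\Id$ on the other two.

Each node $\nu$ is assigned a register $r(\nu)$. The root gets register $1$, and the two children of a node get, in increasing order, the two registers that this node does not have. Put $L^\nu_w=X_w$ if $\nu$ is not the root, and $L_w^\nu=\delta_{w,0^\ell}\Id$ if it is. For a node $\nu$ at depth $t$, we define a matrix indexed by $S_t$:
\[ M_\nu=\sum_w f_\nu(w)\,(L_w^\nu|_t)^{(r(\nu))}. \]
Since $|S_0|=1$, the matrix $M_{\mathrm{root}}$ has a single entry, which is the value of the network. If $\nu$ is internal, we also define a matrix indexed by $S_{t+1}$:
\[ C_\nu=\sum_{w,x,z}T_\nu(w,x,z)\,(L^\nu_w|_{t+1})^{(r(\nu))}\,(Y_x|_{t+1})^{(r(\nu_1))}\,(Y_z|_{t+1})^{(r(\nu_2))}. \]
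Note that $C_\nu$ depends on $T_\nu$ but not on the functions at the descendants of $\nu$.

\begin{lemma}
\label{lemma:recursion}
Let $\nu$ be an internal node at depth $t$, and write $U=M_{\nu_1}$, $V=M_{\nu_2}$ and $C=C_\nu$. Then $M_\nu$ is the submatrix, with rows and columns in $S_t$, of
\begin{equation}
\label{eq:four}
UVC-UCV-VCU+CVU .
\end{equation}
\end{lemma}

\begin{proof}
List the registers in the order $r(\nu),r(\nu_1),r(\nu_2)$, and let all matrices on one register be restricted to $\Omega_{t+1}$. Then
\begin{align*}
U&=\sum_{x'}f_{\nu_1}(x')\ \Id\otimes X_{x'}\otimes\Id,\\
V&=\sum_{z'}f_{\nu_2}(z')\ \Id\otimes\Id\otimes X_{z'},\\
C&=\sum_{w,x,z}T_\nu(w,x,z)\ L_w^\nu\otimes Y_x\otimes Y_z .
\end{align*}
In the four products of~\eqref{eq:four}, each of $U$ and $V$ stands before or after $C$, in all four combinations, and each one that stands after $C$ contributes a minus sign. As $R$ is commutative,~\eqref{eq:four} equals the sum over all $w,x,z,x',z'$ of
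\[ T_\nu(w,x,z)f_{\nu_1}(x')f_{\nu_2}(z')\ \ L_w^\nu\otimes(X_{x'}Y_x-Y_xX_{x'})\otimes(X_{z'}Y_z-Y_zX_{z'}). \]
Taking the submatrix on $S_t$ restricts each of the three Kronecker factors to $\Omega_t$. By Lemma~\ref{lemma:commutator}, the second and third factor become $\delta_{x'x}\Id$ and $\delta_{z'z}\Id$. What remains is $\sum_w f_\nu(w)\ L_w^\nu|_t\otimes\Id\otimes\Id=M_\nu$.
\end{proof}

\subsection{Branching programs and machines for tree networks}
\label{subsection:simulation}

Lemma~\ref{lemma:recursion} expresses the value of a network through products of matrices of order $2^{O(\ell\sqrt h)}$. We first read it as a branching program.

\begin{theorem}
\label{theorem:networkabp}
Consider a tree network over a polynomial ring over a field, in which every $T_\nu$ takes constant values and every leaf function takes values of degree at most one. Its value is computed by an algebraic branching program of size $2^{O(\ell\sqrt h+h)}$.
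\end{theorem}

\begin{proof}
We allow programs with one source for each row and one sink for each column of a matrix. Each entry of the matrix is then the sum over the paths from its source to its sink. Let $m=|S_h|$, which is $2^{O(\ell\sqrt h)}$ by Lemma~\ref{lemma:encoding}.

The entries of $C_\nu$, and those of $M_\nu$ for a leaf $\nu$, have degree at most one. So each of these matrices has a program with at most $2m$ vertices. To multiply matrices, we join the sinks of one program to the corresponding sources of the next by edges labeled $1$.

For an internal node at depth $t$, take disjoint programs for the four products in~\eqref{eq:four}. Add new sources and sinks indexed by $S_t$. Join each new source to the four corresponding old sources by edges labeled with the signs of the products. Join the four old sinks of each element of $S_t$ to its new sink by edges labeled $1$. By Lemma~\ref{lemma:recursion}, the result computes $M_\nu$.

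Let $v_j$ be the largest size of these programs over nodes of height at most $j$. Then $v_0\leq 2m$ and $v_j\leq 4(2v_{j-1}+2m)+2m$, so $v_h\leq 4\cdot 8^h m$. The program at the root has one source and one sink, and computes the value.
\end{proof}

For the uniform version, suppose that each input string of length $n$ determines a tree network over $\Z$ in which all leaf functions and all $T_\nu$ take values in $\{0,1\}$. We call these networks \emph{explicit} if the following holds.
\begin{itemize}
\item The numbers $\ell$ and $h$ are at most $n^{O(1)}$, and nodes have names of $O(\log n)$ bits.
\item In $n^{O(1)}$ time and $O(\ell+\log n)$ space, we can compute $\ell$, $h$, the root, the parent and children of a given node, and any given value of a leaf function or of a function $T_\nu$.
\end{itemize}

\begin{theorem}
\label{theorem:networkmachine}
The value of an explicit tree network is the gap of a signed machine that uses $n^{O(1)}$ time and $O(\ell\sqrt h+h+\log n)$ space.
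\end{theorem}

\begin{proof}
The machine keeps a triple $c\in S_h$, encoded as in Lemma~\ref{lemma:encoding}, and a sign. We say that a nondeterministic procedure \emph{implements} a matrix $M$ indexed by $S_t$ if the following holds when it starts with $c\in S_t$. Every run that does not abort ends with some $c'\in S_t$, and $M[c,c']$ is the number of runs that end with $c'$ and keep the sign, minus the number that end with $c'$ and flip it. Running two procedures in sequence implements the product of their matrices. Choosing one of them nondeterministically implements the sum.

All guesses below are made by guessing a bit string of a fixed length and aborting unless it is the padded encoding of an object of the right kind. So each object is guessed on exactly one path.

To implement $C_\nu$ for a node at depth $t$, guess $c'\in S_{t+1}$ and labels $w,x,z$. Compute the entry $p$, in row $c$ and column $c'$, of the summand of $C_\nu$ with index $(w,x,z)$. By Lemma~\ref{lemma:entries}, we can do so within the bounds, and $|p|\leq 2^\ell$. Guess an integer in $[1,2^\ell]$ and abort if it exceeds $|p|$. Otherwise, flip the sign if $p<0$, and replace $c$ by $c'$. The matrix $M_\nu$ of a leaf is implemented in the same way.

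To implement $M_\nu$ for an internal node at depth $t$, choose one of the four products in~\eqref{eq:four} and multiply the sign by its coefficient. Run the procedures for its three factors from left to right, using recursion for $U$ and $V$. Then abort unless the current triple is in $S_t$. This is correct by Lemma~\ref{lemma:recursion}.

The machine starts with the unique element of $S_0$ and a positive sign, runs the procedure for the root, and outputs the sign. Its gap is the single entry of $M_{\mathrm{root}}$.

Each of the four products contains each child once. So a computation path calls the procedure of every node at most once, and takes polynomial time. The triples $c$ and $c'$ and the temporary data take $O(\ell\sqrt h+\log n)$ bits, and only $c$ and the sign are kept across a recursive call. We store the name of the current node and recompute its parent when we return. For each of its at most $h$ ancestors, we store only the register number, the chosen product, and the position in that product. This takes $O(h)$ bits.
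\end{proof}

\section{Applications}
\label{section:applications}

We apply the two theorems of Subsection~\ref{subsection:simulation} to arithmetic circuits (Subsection~\ref{subsection:circuits}), to {\sc Binary CSP} (Subsection~\ref{subsection:csp}), and to the classes $\XALP$ and $\LOGCFL$ (Subsection~\ref{subsection:classes}).

\subsection{Arithmetic circuits and determinants}
\label{subsection:circuits}

A shallow circuit is a tree network in which the labels are names of gates.

\begin{lemma}
\label{lemma:circuitnetwork}
The output of a circuit with $N\geq 2$ gates and depth at most $h$ is the value of a tree network on the complete binary tree of depth $h$, with $\ell=O(\log N)$. The values of the leaf functions are $0$, $1$, and labels of input gates. The values of the functions $T_\nu$ are $0$, $1$, and coefficients of sum gates.
\end{lemma}

\begin{proof}
Add an input gate $u$ labeled $1$. Name the gates by distinct strings of an even length $\ell=O(\log N)$, with $0^\ell$ for the output gate. At each leaf, let $f_\nu(w)$ be the label of $w$ if $w$ is an input gate, and $0$ otherwise. At each internal node, let $T_\nu(w,x,z)$ be
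\begin{itemize}
\item $1$, if $w$ is an input gate, $x=w$ and $z=u$;
\item the coefficient of the gate $x$ in $w$, if $w$ is a sum gate and $z=u$;
\item $1$, if $w$ is a product gate with first argument $x$ and second argument $z$;
\item $0$, in all other cases.
\end{itemize}
By induction on $j$, if $\nu$ has height $j$ and the gate $w$ has depth at most $j$, then $f_\nu(w)$ is the polynomial computed at $w$. Apply this to the root and the output gate.
\end{proof}

\begin{theorem}
\label{theorem:circuits}
Over any field, if a polynomial of degree $d\geq 2$ has an arithmetic circuit of size $s$, then it has an algebraic branching program of size $(sd)^{O(\sqrt{\log d})}$. The same bound holds for its determinantal complexity.
\end{theorem}

\begin{proof}
By Theorem~\ref{theorem:vsbr} and Lemma~\ref{lemma:circuitnetwork}, the polynomial is the value of a tree network with $\ell=O(\log(sd))$ and $h=O(\log d)$. This network satisfies the hypothesis of Theorem~\ref{theorem:networkabp}. So we get a branching program of size
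\[ 2^{O(\ell\sqrt h+h)}=(sd)^{O(\sqrt{\log d})}. \]

The step to determinants is standard~\cite{Valiant79,MP08}. Let $H$ be the matrix of edge labels of the program. As the graph is acyclic, $\Id-H$ has determinant $1$ and inverse $\sum_{j\geq 0}H^j$. The polynomial is an entry of this inverse. By Cramer's rule, it is a minor of $\Id-H$ up to a sign, and the sign can be absorbed in one row.
\end{proof}

\begin{corollary}
Every family in $\VP$ has algebraic branching programs of size $n^{O(\sqrt{\log n})}$, and has determinantal complexity $n^{O(\sqrt{\log n})}$.
\end{corollary}

So the monotone separation of~\cite{HY16}, with its exponent $\Omega(\log n)$, has no counterpart for general branching programs. In the other direction, the permanent belongs to $\VNP$~\cite{Valiant79}. Hence, to prove $\VP\neq\VNP$, it suffices to show that its determinantal complexity is not $n^{O(\sqrt{\log n})}$.

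\subsection{Binary CSP: from treewidth to pathwidth}
\label{subsection:csp}

{\sc Binary CSP} is complete for $\XNLP$ when parameterized by pathwidth~\cite{BGNS21}, and for $\XALP$ when parameterized by treewidth~\cite{BGJPP22}. We compare the two versions of its counting problem. In this subsection, $n$ is the size of the input, including the decomposition.

\begin{theorem}
\label{theorem:cspmachine}
There is a signed machine that, given an instance $I$ of {\sc Binary CSP} with domains of size at most $q\geq 2$ and a tree decomposition of width $k\geq 1$, has gap $\#I$ and uses $n^{O(1)}$ time and
\[ O\bigl(k\log q\,\sqrt{\log n}+\log n\bigr) \]
space. The constants do not depend on $k$ or $q$.
\end{theorem}

\begin{proof}
We work with the decomposition from Lemma~\ref{lemma:balance}, recomputing its bits when they are needed. It has depth $h=O(\log n)$. Encode an assignment to a bag by listing the indices of its values in the order of the variables, padded with zeros to a common even length $\ell=O(k\log q)$. Call a label \emph{valid} for a node if it encodes an assignment to the bag of that node that satisfies all constraints within this bag.

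For a leaf $\nu$, let $f_\nu(w)=1$ if $w$ is valid for $\nu$. For an internal node $\nu$, let $T_\nu(w,x,z)=1$ if $w$, $x$ and $z$ are valid for $\nu$, $\nu_1$ and $\nu_2$ respectively, and each of $x$ and $z$ agrees with $w$ on their common variables. All other values are $0$.

The root has an empty bag, so its only valid label is $0^\ell$. Hence the value of the network counts the ways to give each node a valid label so that adjacent nodes agree on common variables. By the definition of a tree decomposition, these labelings correspond bijectively to the solutions of $I$. The network is explicit, and Theorem~\ref{theorem:networkmachine} applies.
\end{proof}

\begin{corollary}
For instances of {\sc Binary CSP} with domains of constant size and a given tree decomposition of width $O(\sqrt{\log n})$, the number of solutions is a function in $\GapL$.
\end{corollary}

We now turn the machine back into an instance of {\sc Binary CSP}.

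\begin{theorem}
\label{theorem:pathwidth}
Given an instance $I$ of {\sc Binary CSP} with a tree decomposition of width $k\geq 1$, we can compute in $O(\log n)$ space two instances $I^+$ and $I^-$ of size $n^{O(1)}$, with path decompositions of width $O(k\sqrt{\log n})$, such that
\[ \#I=\#I^+-\#I^- . \]
The constants do not depend on $k$.
\end{theorem}

\begin{proof}
Take the machine of Theorem~\ref{theorem:cspmachine} with $q\leq n$. We may assume that it has one binary work tape, of length $O(k\log^{3/2}n)$. We let a halted machine repeat a unique idle transition, so that all paths have the same length $T=n^{O(1)}$. Cut the work tape into $m=O(k\sqrt{\log n})$ blocks of $\lceil\log n\rceil$ cells. For each step $i\in[1,T]$, we create the following variables.
\begin{itemize}
\item A \emph{control variable} $p_i$. Its value gives the positions of the two heads and the transition used in step $i$. We allow only values in which the transition reads the input symbol that is actually at the given position.
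\item A \emph{block variable} $b_{i,j}$ for each $j\in[1,m]$. Its value gives the contents of block $j$ before and after step $i$.
\end{itemize}
All domains have size $n^{O(1)}$. There are three kinds of constraints.
\begin{itemize}
\item The control state and head positions that result from $p_i$ are those with which $p_{i+1}$ starts.
\item If $p_i$ puts the work head in block $j$, then $b_{i,j}$ shows the symbol that the transition reads, and changes as the transition prescribes. Otherwise its two contents are equal.
\item The contents of $b_{i,j}$ after step $i$ are those of $b_{i+1,j}$ before step $i+1$.
\end{itemize}
Restrict the domains for $i=1$ to the initial configuration of the machine. In $I^+$, restrict $p_T$ to transitions into the halting state with output $1$. In $I^-$, do the same for output $-1$.

The solutions of $I^+$ and $I^-$ correspond bijectively to the computation paths with output $1$ and $-1$, respectively. So $\#I^+-\#I^-$ is the gap, which is $\#I$. Taking the variables of steps $i$ and $i+1$ as the $i$th bag gives a path decomposition of width $2m+1$. Both instances can be written down using a constant number of counters of $O(\log n)$ bits.
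\end{proof}

\subsection{The classes $\XALP$ and $\LOGCFL$}
\label{subsection:classes}

\begin{theorem}
\label{theorem:xalp}
Every problem in $\XALP$ is decided by a signed machine in $f(k)n^{O(1)}$ time and $f(k)\log^{3/2}n$ space, for some computable function $f$.
\end{theorem}

\begin{proof}
By Theorem~\ref{theorem:xalphard}, there is a pl-reduction to {\sc Binary CSP} with a tree decomposition of width at most $g(k)$, for a computable function $g$. The reduction runs in $2^{O(g(k))}n^{O(1)}$ time, which also bounds the size of its output. Run the machine of Theorem~\ref{theorem:cspmachine} on this output, recomputing each bit when it is read. The gap is the number of solutions, which is positive exactly on yes-instances.
\end{proof}

The class $\LOGCFL$ consists of the languages that reduce in logarithmic space to a context-free language. Venkateswaran~\cite{Venkateswaran91} proved that these are the languages with logspace-uniform Boolean circuits of polynomial size and depth $O(\log n)$, built from literals, {\sc and}-gates with two arguments, and {\sc or}-gates with any number of arguments.

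\begin{theorem}
\label{theorem:logcfl}
Every language in $\LOGCFL$ is decided by a signed machine in polynomial time and $O(\log^{3/2}n)$ space. Within the same bounds, there is a probabilistic machine that accepts with probability greater than $1/2$ exactly the strings in the language.
\end{theorem}

\begin{proof}
In the Boolean circuit, replace the literals by their values $0$ and $1$, the {\sc or}-gates by sums, and the {\sc and}-gates by products over $\Z$. Every gate now computes a non-negative integer, which is positive exactly when the Boolean gate is true. The network of Lemma~\ref{lemma:circuitnetwork} for this circuit has $\ell,h=O(\log n)$. It is explicit, because the circuit is logspace-uniform. Theorem~\ref{theorem:networkmachine} gives the signed machine.

For the second statement, make this machine guess exactly $T=n^{O(1)}$ bits on every path, by adding guesses at the end and giving output $0$ unless all added guesses are zero. This does not change the gap $G$. Replace the guesses by fair coins. Accept on output $1$, reject on output $-1$, and decide by one more coin on output $0$. The acceptance probability is $1/2+G/2^{T+1}$.
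\end{proof}

\section{Conclusion}
\label{section:conclusion}

With subtraction, a tree of depth $h$ costs a factor $O(\sqrt h)$ rather than $O(h)$ in the length of the labels. We close with two directions in which this is not the last word.

\subsection{Nondeterministic and deterministic space}
Our machines rely on cancellation between computation paths. We do not know whether $\LOGCFL$ is contained in ordinary nondeterministic space $o(\log^2 n)$, or whether Theorem~\ref{theorem:pathwidth} has a version for satisfiability with a single instance. The conjecture of~\cite{BGNS21} that $\XNLP\neq\XALP$ remains open, but Theorem~\ref{theorem:xalp} shows that the full logarithmic overhead is not needed in the signed setting.

The method also gives no smaller formulas and no better deterministic space bound. In particular, it does not bear on the conjecture of Pilipczuk and Wrochna~\cite{PW18}, discussed in~\cite{BGNS21} as the Slice-wise Polynomial Space Conjecture.

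\subsection{Below the square root}
The proof of Theorem~\ref{theorem:networkabp} uses only two properties of the sets $\Omega_0\subseteq\cdots\subseteq\Omega_h$: the identity of Lemma~\ref{lemma:commutator}, and the size of $\Omega_h$. Any smaller nonempty sets that support the same identity give smaller branching programs. A construction over a field with $|\Omega_h|\leq 2^{O(\ell+h)}$ would prove $\VP=\VBP$ over that field. What is the least possible size of $\Omega_h$? This is a question in linear algebra, and a lower bound of $2^{\Omega(\ell\sqrt h)}$ would show that further progress needs a different identity.

\end{document}
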